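\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}

\newcommand{\chiv}{\vec\chi}
\newcommand{\alphav}{\vec\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title{Polynomial-Size Acyclic Sets and\\ Approximate Coloring of Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of vertices in a digraph is \emph{acyclic} if it induces no directed cycle, and a digraph is \emph{$\ell$-dicolorable} if $\ell$ acyclic sets cover it.

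We show that if an acyclic set of linear size exists, then one of polynomial size can be found efficiently. There is an absolute constant $c>0$ such that, for every fixed $k$, a randomized polynomial-time algorithm finds an acyclic set of size $n^{c/\log k}$ in every $n$-vertex digraph that has one of size $n/k$. Nothing is assumed about the other vertices, and the exponent of the running time does not depend on $k$.

It follows that $\ell$-dicolorable digraphs can be colored with $O(n^{1-c/\log \ell})$ colors in time $n^{O(1)}$. The previous bound was $\ell\cdot n^{1-1/\ell}$ colors in time $O(n^{2\ell})$. Improving $c/\log\ell$ by an unbounded factor would give a polynomial-time algorithm that colors $3$-colorable graphs with $n^{\eps}$ colors, for every $\eps>0$.
\end{abstract}

\section{Introduction}

Let $D$ be a digraph on $n$ vertices, without loops but possibly with digons (directed $2$-cycles). A set of vertices is \emph{acyclic} if it induces no directed cycle. We write $\alphav(D)$ for the largest size of an acyclic set. The \emph{dichromatic number} $\chiv(D)$ is the least number of acyclic sets that cover $V(D)$~\cite{NL82}, and $D$ is \emph{$\ell$-dicolorable} if $\chiv(D)\le\ell$. If every edge of a graph is replaced by a digon, these parameters become the independence number and the chromatic number.

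For graphs, approximation under the promise of a very good solution has a long history. Wigderson~\cite{Wig83} colors $\ell$-colorable graphs with $O(n^{1-1/(\ell-1)})$ colors, and Karger, Motwani and Sudan~\cite{KMS98} use $\tilde O(n^{1-3/(\ell+1)})$. For $\ell=3$, a recent result is $O(n^{0.1537})$~\cite{DKYY26}. A full coloring is not needed to find a large independent set. If the independence ratio exceeds $1/k$ by a constant, Alon and Kahale~\cite{AK98} find one of size $\tilde\Omega(n^{3/(k+1)})$. Lovett~\cite{Lov26} recently applied methods of additive combinatorics to this problem. Given an independent set of size $2^{-t}n$, with $t$ up to order $(\log n)^{1/3}$, he finds one of size $2^t$ in time $n^{O(t)}$.

Much less is known for digraphs. Recognizing $2$-dicolorable digraphs is NP-hard~\cite{BFJKM04}, even among tournaments~\cite{CHZ07}, although $2$-dicolorable tournaments can be colored with a constant number of colors~\cite{KN24}. Chalermsook, Gahlawat, Klingelhoefer, Newman and Tang~\cite{CGKNT26} proved that $\alphav$ and $\chiv$ are hard to approximate within $n^{1-\eps}$ in tournaments. They also gave an algorithm for general $\ell$-dicolorable digraphs, which uses $\ell\cdot n^{1-1/\ell}$ colors and runs in time $O(n^{2\ell})$.

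That algorithm guesses a sink of a color class, whose out-neighborhood is $(\ell-1)$-dicolorable. It thus eliminates one color at a time, and it gives nothing if we only know that one large acyclic set exists. The usual tools do not help here either. The $O(\log n\log\log n)$-approximation for directed feedback vertex set~\cite{Sey95,ENSS98} may delete every vertex when the optimum deletes a constant fraction. Vector coloring uses the fact that an edge excludes one of its ends from the solution, whereas an arc excludes nothing, and the cycles that matter may be long. We are not aware of an earlier polynomial-time algorithm that finds an acyclic set of polynomial size under the promise $\alphav(D)\ge n/2$.

\subsection{Our Results}

Our main result (Theorem~\ref{thm:main}) finds an acyclic set of size $n^{c/\log k}$ whenever $\alphav(D)\ge n/k$. Here $k$ is any fixed number and $c>0$ is an absolute constant. As a consequence, we color $\ell$-dicolorable digraphs with $O(n^{1-c/\log\ell})$ colors (Corollary~\ref{cor:color}). Compared with~\cite{CGKNT26}, the saving in the exponent grows from $1/\ell$ to $c/\log\ell$, the exponent of the running time no longer depends on $\ell$, and the promise is weaker.

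In Section~\ref{sec:limit} we observe that $1/\log\ell$ is a natural threshold. Beating it by any unbounded factor would color $3$-colorable graphs with $n^\eps$ colors for every $\eps>0$, which is a well-known open problem. Our constant $c$ is very small, so the number of colors improves on~\cite{CGKNT26} only for large $\ell$. In particular, we do not improve their bound of $2\sqrt n$ for $\ell=2$. Theorem~\ref{thm:main}, on the other hand, is of interest already for $k=2$.

The proof is a density increment argument, in the spirit of~\cite{Lov26}. Its last step (Lemma~\ref{lem:hole}) uses the odd-moment \emph{unbalancing} argument of Kelley and Meka~\cite{KM23}; see~\cite{KLM24} for a version for matrices. For undirected graphs, this step is essentially all that is needed. The main work is to deal with long directed cycles, which we do in Section~\ref{sec:search} by repeatedly shortening a random walk. The term \emph{blockade}, and recursion on blockades, come from work on the Erd\H{o}s--Hajnal conjecture such as~\cite{CSSS23}.

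\section{Finding Large Acyclic Sets}\label{sec:main}

We prove the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every fixed $k\ge2$, a randomized algorithm, given an $n$-vertex digraph $D$ with $\alphav(D)\ge n/k$, finds with high probability an acyclic set of size at least $n^{c/\log k}$. It runs in time $O_k(n^{C})$, where $C$ is an absolute constant.
\end{theorem}

Removing such sets one after another gives a coloring. Halving the number $n'$ of uncolored vertices takes $O(n'^{\,1-c/\log\ell})$ colors, and these bounds form a geometric series. Once $n'\le\sqrt n$, we give each vertex its own color.

\begin{corollary}\label{cor:color}
For every fixed $\ell\ge2$, an $\ell$-dicolorable digraph can be colored with $O(n^{1-c/\log\ell})$ colors in randomized time $O_\ell(n^{C+1})$. It suffices that every induced subdigraph has an acyclic set containing a $1/\ell$ fraction of its vertices.
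\end{corollary}

\paragraph{High-level overview:} Let $I$ be the unknown acyclic set and let $s$ be the size that we want. We make progress in two ways. A \emph{blockade} is a sequence of $t$ large sets with very few backward arcs between them. Nested blockades with $s$ sets in total give an acyclic set of size $s$. An \emph{increment} is a subset in which $I$ is denser. We can afford to shrink the vertex set by a factor $s^{O(1)}$ for each doubling of the density, because there are at most $\log_2k$ doublings.

In a graph, any dense set of edges avoids $I\times I$, and this alone yields such an increment. In a digraph, we split $I$ into an early half $I^-$ and a late half $I^+$, with no arc from $I^+$ to $I^-$. If we find no blockade, we can build a random walk of polylogarithmic length whose two ends are independent and nearly uniform. This walk often starts near $I^+$ and ends near $I^-$, so it must somehow avoid $I$ along the way. But it can spread this over all its steps. One step then reveals too little to pay for a factor $s^{O(1)}$.

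We therefore shorten the walk. We insert mixing walks between its steps, condition on a few vertices, and resample a short segment on which the passage from late to early takes place. The conditioning may lower the density of $I$. However, it preserves the density on average, so in that case some other outcome raises it. This gives a small increment whose cost is even smaller than its gain, because the inserted walks mix quickly. Otherwise we arrive at a walk of constant length, where unbalancing gives a constant-factor increment.

\subsection{Main Lemmas}

Throughout, $k$ is fixed and $n$ is large in terms of $k$; smaller instances are solved by brute force. Logarithms are natural, and ``with high probability'' means with probability $1-n^{-\omega(1)}$. We set
\[
s=\lceil n^{c/\log k}\rceil,\quad \beta=2^{1000},\quad C_1=50\beta,\quad \gamma=\frac1{C_1+2},\quad M=s^{2/\gamma+2C_1},\quad S=M^4s^{12}.
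\]
We let $\eta_0>0$ be a sufficiently small absolute constant. The absolute constants $C_2$ and $C_3$ are chosen after $\eta_0$, and $c$ is chosen last. In particular, $S\le n^{1/100}$. If any procedure comes across an acyclic set of size $s$, the whole algorithm stops and returns it. This always counts as the desired outcome, and we omit it from the statements.

We work inside a set $U$ of $N\ge\sqrt n$ vertices. A measure on $U^r$ is \emph{$K$-flat} if every point has mass at most $K/N^r$. We write $\nu(g)$ for the integral of $g$ with respect to $\nu$.

Fix an acyclic set $I$ with $|I|\ge n/k$. Its \emph{density} in $U$ is $|I\cap U|/N$. When this is at least $1/(2k)$, we put
\[
f=\frac{N}{|I\cap U|}\,\mathbf 1_{I\cap U}.
\]
Then $0\le f\le 2k$, and $f$ has average $1$ on $U$. Cut a topological order of $I\cap U$ in the middle, into an early half $I^-$ and a late half $I^+$, and let $f^\pm=f\cdot\mathbf 1_{I^\pm}$. No arc goes from $I^+$ to $I^-$. The algorithm does not know $f$, and the word \emph{correct} will always refer to a condition that involves $f$.

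\begin{definition}
A \emph{blockade} of $U$ is a sequence of $t$ disjoint subsets of $U$ (the \emph{blocks}) of a common size $b$, where $2\le t\le s^2$ and $Nt^{-C_1}\le b\le N/(2t)$, such that at most $s^{11}N^2/S$ arcs go from a later block to an earlier one.
\end{definition}

\begin{definition}
A \emph{small increment} is a pair $(\nu,\theta)$, where $(\log s)^{-1/2}/9\le\theta\le1$ and $\nu$ is an $s^\theta$-flat distribution on $U$. It is \emph{correct} if $\nu(f)\ge1+\theta$.

A randomized procedure \emph{finds a large increment} if, for some $\lambda\ge1+\eta_0$, with probability at least $s^{-C_2\log\lambda}$ it returns $\lambda$ and an $s^{C_2\log\lambda}$-flat distribution $\nu$ on $U$ with $\nu(f)\ge\lambda$.
\end{definition}

A \emph{walk} of length $m$ is a random sequence $(X_0,\dots,X_m)$ in $U$ in which some steps are marked as \emph{jumps} and every other step $X_tX_{t+1}$ is an arc. Its \emph{defect} is the expected number of jumps. Its \emph{marginals} are the laws of the $X_t$. The \emph{arc measure} of step $t$ is the law of $(X_t,X_{t+1})$ restricted to the event that this step is not a jump.

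\begin{definition}
An \emph{$\eta$-route} is a walk such that
\begin{enumerate}
\item[(R1)] $X_0$ and $X_m$ are independent, and $1\le m\le\eta^{-1/100}$;
\item[(R2)] its marginals are $s^\eta$-flat and its arc measures are $Ss^\eta$-flat;
\item[(R3)] its defect is at most $\eta/\log s$.
\end{enumerate}
It is \emph{correct} if in addition
\begin{enumerate}
\item[(R4)] $\E f(X_t)\ge1-\eta$ for every $t$;
\item[(R5)] $\E f^+(X_0)$ and $\E f^-(X_m)$ are both at least $1/3-\eta^{1/100}$.
\end{enumerate}
\end{definition}

We store a walk by recording, for each $t$, the joint law of $(X_0,X_t,X_{t+1},X_m)$ and the mark of step $t$. The properties above depend only on these tables. We may always take the walk to be a Markov chain once its two ends are fixed, so the operations below take polynomial time. We describe them in exact arithmetic. The construction of a walk has polylogarithmic depth, each operation magnifies errors in total variation by at most a polynomial factor (except with negligible probability), and our estimates have slack. Polynomially many bits of precision therefore suffice.

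The theorem rests on two lemmas, proved in Sections~\ref{sec:search} and~\ref{sec:increment}.

\begin{lemma}\label{lem:search}
There is a randomized polynomial-time procedure \textsc{Search} that, given $U$, returns either a blockade of $U$ or a list of at most $\log^7n$ small increments and $\eta_0$-routes. If $I$ has density at least $1/(2k)$ in $U$, then with high probability it returns a blockade or a list containing a correct item.
\end{lemma}

\begin{lemma}\label{lem:route}
There is a randomized polynomial-time procedure that, given a correct $\eta_0$-route, finds a large increment.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

For a $K$-flat distribution $\nu$ on $U$, let $\textsc{Sample}(\nu,K)$ be the random set that contains each $u$ independently with probability $\nu(u)N/K$. Chernoff's bound gives the following.

\begin{observation}\label{obs:sample}
Let $N/K\ge n^{1/4}$. With high probability, $\textsc{Sample}(\nu,K)$ has size $(1\pm n^{-1/10})N/K$. If $\nu(f)\ge1$, then with high probability the density of $I$ in it is at least $(1-n^{-1/20})\nu(f)$ times its density in $U$.
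\end{observation}

We resample whenever the size is not as stated. The algorithm runs in phases. A phase starts from a set $U_0$ and calls the following procedure on it.

\medskip
\begin{algorithm}[H]
\caption{\textsc{Grow}$(U)$}
Input: A subset $U$ of $U_0$.

Output: A sequence of disjoint subsets of $U$.
\begin{enumerate}
\item Record $U$. If $|U|<|U_0|s^{-2/\gamma}$, return $(U)$. Otherwise run \textsc{Search}$(U)$.
\item If it returns a blockade $B_1,\dots,B_t$, let $B_0$ be the rest of $U$. Return the longer of \textsc{Grow}$(B_0)$ and the concatenation of \textsc{Grow}$(B_1),\dots,$ \textsc{Grow}$(B_t)$.
\item Otherwise record the routes in the list, and call \textsc{Grow} on $\textsc{Sample}(\nu,s^\theta)$ for each small increment $(\nu,\theta)$ in the list. Return the longest of the results and $(U)$.
\end{enumerate}
\end{algorithm}
\medskip

\begin{claim}\label{clm:transversal}
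A phase makes at most $M^2$ calls, each on a set of size at least $|U_0|/M$. If \textsc{Grow}$(U_0)$ returns at least $s$ sets, then choosing a random vertex from each gives an acyclic set with probability at least $1-1/s$.
\end{claim}

\begin{proof}
A child of the call on $U$ has size at least $|U|s^{-2C_1}$, which gives the lower bound on sizes. The sizes of the children add up to at most $|U|$. In Step~3 they add up to at most $|U|/2$, because $s^\theta\ge\exp(\sqrt{\log s}/9)$. Every child is thus smaller than its parent by at least $|U_0|/M$. So the recursion tree has at most $M$ levels, each with at most $M$ calls.

An arc from a later returned set to an earlier one is a backward arc of one of at most $M^2$ blockades. Both its ends are chosen with probability at most $(M/|U_0|)^2$. The expected number of backward arcs among the chosen vertices is therefore at most $M^4s^{11}/S=1/s$.
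\end{proof}

Suppose that $I$ has density $\alpha\ge1/k$ in $U_0$. Let $\rho(U)$ be the density of $I$ in $U$ divided by $\alpha$, and let $\sigma=\eta_0/10$. We assume that the high-probability events of Lemma~\ref{lem:search} and Observation~\ref{obs:sample} hold in all calls.

\begin{claim}\label{clm:grow}
At least one of the following holds.
\begin{enumerate}
\item[(i)] \textsc{Grow}$(U_0)$ returns at least $s$ sets.
\item[(ii)] Some recorded set $U$ has $\rho(U)>1+\sigma$.
\item[(iii)] A correct route is recorded in a set $U$ with $\rho(U)\ge1-\sigma$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose that (ii) and (iii) fail, and define
\[
\phi(U)=\frac{\log s}{\gamma\sigma}\,\bigl(\rho(U)-1+\sigma\bigr)-\log\frac{|U_0|}{|U|}.
\]
We show by induction from the leaves that \textsc{Grow}$(U)$ returns at least $e^{\gamma\phi(U)}$ sets. For $U=U_0$ this is (i).

The statement is trivial if $\phi(U)\le0$. Otherwise $\rho(U)>1-\sigma$, and $\rho(U)\le1+\sigma$ gives $|U|>|U_0|s^{-2/\gamma}$. So \textsc{Search} is run, and it returns a blockade or a correct small increment.

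Consider a blockade with $t$ blocks of size $b$. Let $w=tb/N$, and let $\bar\phi$ be the average of $\phi$ over the blocks. Then
\[
\phi(U)=w\bar\phi+(1-w)\phi(B_0)+H,
\]
where
\[
H=w\log\frac Nb+(1-w)\log\frac1{1-w}\le w(C_1\log t+1)\le\frac{w\log t}{\gamma}.
\]
By induction and convexity, the concatenation has at least $te^{\gamma\bar\phi}$ sets, and \textsc{Grow}$(B_0)$ has at least $e^{\gamma\phi(B_0)}$. The logarithm of the larger of these two numbers is at least
\[
w(\log t+\gamma\bar\phi)+(1-w)\gamma\phi(B_0)\ge\gamma\phi(U).
\]

For a correct small increment $(\nu,\theta)$, the sampled set $U'$ has $\rho(U')\ge\rho(U)+\theta/2$. Hence
\[
\phi(U')\ge\phi(U)+\frac{\theta\log s}{2\gamma\sigma}-\theta\log s-1\ge\phi(U),
\]
and we are again done by induction.
\end{proof}

\begin{algorithm}[H]
\caption{\textsc{AcyclicSet}$(D,k)$}
Set $U_0=V(D)$. Repeat for at most $1+\log k/\log(1+\sigma)$ phases, giving up if $|U_0|<n^{0.9}$:
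\begin{enumerate}
\item Run \textsc{Grow}$(U_0)$. If it returns at least $s$ sets, choose a random vertex from each, and output these vertices if they form an acyclic set.
\item Otherwise choose a recorded item uniformly at random. If it is a set, make it the new $U_0$. If it is a route, apply Lemma~\ref{lem:route} to get $(\nu,\lambda)$, and make $\textsc{Sample}(\nu,s^{C_2\log\lambda})$ the new $U_0$.
\end{enumerate}
\end{algorithm}
\medskip

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A phase records at most $M^3$ items. In case (i) of Claim~\ref{clm:grow} we finish, by Claim~\ref{clm:transversal}. In case (ii), with probability at least $M^{-3}$ we multiply the density by at least $1+\sigma$, and the size drops by a factor at most $M$. In case (iii), for some $\lambda\ge1+\eta_0$, with probability at least $M^{-3}s^{-C_2\log\lambda}/2$ we multiply the density by at least
\[
(1-\sigma)(1-o(1))\lambda\ge\sqrt\lambda\ge1+\sigma,
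\]
and the size drops by a factor at most $2Ms^{C_2\log\lambda}$.

Choose $C_3$ large. In cases (ii) and (iii) there is then some $\lambda'\ge1+\sigma$ such that, with probability at least $2s^{-C_3\log\lambda'}$, the density is multiplied by at least $\lambda'$ and the size drops by a factor at most $s^{C_3\log\lambda'}$. The density never exceeds $1$. So, by downward induction on $\alpha$, if $|U_0|\ge n^{0.9}s^{C_3\log(1/\alpha)}$ then the algorithm succeeds from $U_0$ with probability at least $s^{-C_3\log(2/\alpha)}$.

Now choose $c$ so small that $s^{C_3\log(2k)}\le n^{1/10}$. This also meets the size condition of Observation~\ref{obs:sample} along a successful run. One run succeeds with probability at least $n^{-1/10}$, and we repeat it $n$ times. Each phase makes at most $M^2\le n$ calls, so the exponent of the running time is absolute.
\end{proof}

\section{Blockades and Routes}\label{sec:search}

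In this section we prove Lemma~\ref{lem:search}. We first show that, unless we find a blockade, every flat distribution supports a walk that mixes quickly. We use such walks to build a first route, and then to shorten it.

\subsection{Mixing Walks}

For a walk $W$, we write $W(x,z)$ for the probability that it starts at $x$ and ends at $z$. We say that $W$ is \emph{$Q$-mixing on $\nu$} if all its marginals equal $\nu$, its arc measures are at most $S\,\nu\otimes\nu$, and $W(x,z)\le Q\,\nu(x)\nu(z)$ for all $x,z$. Let $K_0=10^{100}$.

\begin{lemma}\label{lem:mix}
Let $K_0\le K\le s$, and let $\nu$ be a $K$-flat distribution on $U$. In randomized polynomial time we can find each of the following.
\begin{enumerate}
\item[(a)] An $s^{20}$-mixing walk on $\nu$ of length $1$ and defect $s^{-2}$.
\item[(b)] Either a blockade of $U$, or a $K$-mixing walk on $\nu$ of defect at most $3K^{-1/10}$. Its length depends only on $K$ and $s$, and is at most $5(\log s/\log K)^{1/1000}$.
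\end{enumerate}
\end{lemma}

\begin{proof}
We describe a step that turns a walk $W$ with marginals $\nu$ into a $Q$-mixing walk, where $K\le Q\le s^{20}$. We use it in two situations:
\begin{itemize}
\item the \emph{first step}, where $W$ has length $0$ and $Q=s^{20}$;
\item a \emph{later step}, where $W$ is $Q^\beta$-mixing.
\end{itemize}
Let $\xi=Q^{-1/10}$. By linear programming, maximize the total mass of a measure $P$ on quadruples $(x,u,v,z)$ in which $uv$ is an arc, subject to the following bounds on its two-dimensional marginals:
\[
P_{xu}\le W,\qquad P_{vz}\le W,\qquad P_{xz}\le\tfrac Q2\,\nu\otimes\nu,\qquad P_{uv}\le S\,\nu\otimes\nu .
\]

\emph{Case 1: the optimum is at least $1-\xi$.} Scale $P$ to have mass exactly $1-\xi$, and add the measure $(W-P_{xu})\otimes(W-P_{vz})/\xi$, marked as a jump. The $(x,z)$-marginal of the added part is at most $\nu\otimes\nu/\xi\le\frac Q2\nu\otimes\nu$. Draw $(x,u,v,z)$ from the resulting distribution. Follow $W$ conditioned on its ends being $x$ and $u$, step to $v$, and follow $W$ conditioned on its ends being $v$ and $z$. Both halves are copies of $W$, so the new walk is $Q$-mixing. If $W$ has length $m$ and defect $d$, the new walk has length $2m+1$ and defect $2d+\xi$.

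\emph{Case 2: the optimum is less than $1-\xi$.} By duality, there are nonnegative functions $a_1,\dots,a_4$ with
\begin{gather}
a_1(x,u)+a_2(v,z)+a_3(x,z)+a_4(u,v)\ge1\quad\text{for all $x,z$ and all arcs $uv$},\label{eq:dual1}\\
W(a_1)+W(a_2)+\tfrac Q2(\nu\otimes\nu)(a_3)+S(\nu\otimes\nu)(a_4)<1-\xi.\label{eq:dual2}
\end{gather}
Draw a triple $(x,u,z)$ with probability $W(x,u)W(u,z)/\nu(u)$. Each coordinate has law $\nu$. By~\eqref{eq:dual2}, with probability at least $\xi/2$ we have $a_1(x,u)+a_2(u,z)\le1-\xi/2$. Split $[0,1)$ into at most $5/\xi$ intervals of length at most $\xi/4$. There is a set $\mathcal F$ of such triples, of probability at least $\xi^2/10$, on which $a_1(x,u)$ lies in a single interval.

For $(x,u,z)$ and $(x',u',z')$ in $\mathcal F$ we have $a_1(x,u)+a_2(u',z')\le1-\xi/4$. So by~\eqref{eq:dual1},
\begin{equation}\label{eq:sep}
a_3(x,z')+a_4(u,u')\ge\xi/4\qquad\text{whenever $uu'$ is an arc.}
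\end{equation}

In a later step we prune $\mathcal F$ twice. First delete the triples with $\nu(u)<\xi^2/(40N)$, and let $Z(x,z)=\{u:(x,u,z)\in\mathcal F\}$. Then delete the triples with $\nu(Z(x,z))<\xi^2Q^{-2\beta}/40$. Every triple has probability at most $Q^{2\beta}\nu(x)\nu(u)\nu(z)$, so each pruning removes probability at most $\xi^2/40$. In both situations, $\mathcal F$ now has probability at least $\xi^2/20$.

Draw $t=\lfloor1/\xi\rfloor$ independent triples $(x_i,u_i,z_i)$ conditioned on $\mathcal F$. For $i\ne j$, the laws of $(x_i,z_j)$ and $(u_i,u_j)$ are at most $400\xi^{-4}\nu\otimes\nu$. By~\eqref{eq:dual2} and Markov's inequality,
\[
\PP[a_3(x_i,z_j)\ge\xi/8]\le6400\,\xi^5,\qquad \PP[a_4(u_i,u_j)\ge\xi/8]\le3200\,\xi^{-5}/S .
\]
With probability at least $3/4$, we therefore have $a_3(x_i,z_j)<\xi/8$ for all $i\ne j$.

In the first step, $t=s^2$. With probability $1-o(1)$ the $u_i$ are distinct and all $a_4(u_i,u_j)$ with $i\ne j$ are below $\xi/8$. By~\eqref{eq:sep}, the $u_i$ then span no arc, and the algorithm stops.

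In a later step, let $Z_i=Z(x_i,z_i)$. By~\eqref{eq:sep}, every arc $uv$ from $Z_i$ to $Z_j$ with $i\ne j$ has $a_4(u,v)\ge\xi/8$. It also has $\nu(u)\nu(v)\ge\xi^4/(1600N^2)$. By~\eqref{eq:dual2}, the number of such arcs is at most
\[
12800\,\xi^{-5}N^2/S\le s^{11}N^2/S.
\]
Since $\nu$ is $Q$-flat, $|Z_i|\ge NQ^{-2\beta-2}$. Since $Q^{1/20}\le t\le s^2$, we can greedily choose disjoint subsets of the $Z_i$ of size $\lceil Nt^{-C_1}\rceil$, and they form a blockade. In both situations the outcome can be checked, so we repeat the sampling until it works.

\emph{Iteration.} The first step proves (a). For (b), let $J\ge1$ be least with $K^{\beta^J}\ge s^{20}$. After the first step, apply later steps with $Q=K^{\beta^{J-1}},\dots,K^\beta,K$. The final length is less than
\[
2^{J+1}=4(\beta^{J-1})^{1/1000}\le5(\log s/\log K)^{1/1000},
\]
and the final defect is at most $2^Js^{-2}+\sum_{r\ge0}2^rK^{-\beta^r/10}\le3K^{-1/10}$.
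\end{proof}

\subsection{A First Route}

From now on, $I$ has density at least $1/(2k)$ in $U$. Let $\eta_*$ be the smallest number of the form $\eta_0^{2^r}$, with $r$ an integer, that is at least $(\log s)^{-1/2}$. Then $\eta_*<(\log s)^{-1/4}$.

\begin{lemma}\label{lem:start}
In randomized polynomial time we can find either a blockade of $U$, or an $\eta_*$-route and at most $\log s$ small increments, such that the route or one of the increments is correct.
\end{lemma}

\begin{proof}
Let $\mu$ be the uniform distribution on $U$. Lemma~\ref{lem:mix}(b) gives a blockade or a $K_0$-mixing walk $W$ on $\mu$. Let $\mu_x$ be the law of the last vertex of $W$ given that the first is $x$. Let $\mu'_z$ be the law of the first vertex given that the last is $z$. Both are $K_0$-flat.

For each pair $x,z$, greedily choose a maximal $S$-flat measure $P_{xz}$ on arcs whose marginals are at most $\mu_x$ and $\mu'_z$. Suppose that its mass is less than $1-10^{-5}$. Let $Y$ and $Y'$ be the sets where the first and second marginal constraints are slack. Both have size at least $10^{-5}N/K_0$. By maximality, every arc from $Y$ to $Y'$ has mass $S/N^2$, so there are at most $N^2/S$ such arcs. Disjoint sets $B_1\subseteq Y'$ and $B_2\subseteq Y$ of size $\lceil N2^{-C_1}\rceil$ then form a blockade.

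Otherwise, complete each $P_{xz}$ by jumps to a coupling of $\mu_x$ and $\mu'_z$. Draw $x$ and $z$ independently from $\mu$, draw $(u,v)$ from this coupling, and join $x$ to $u$ and $v$ to $z$ by conditioned copies of $W$. The resulting walk $W'$ has independent ends, uniform marginals, $S$-flat arc measures, and defect at most $2\cdot10^{-5}$.

It remains to remove the jumps. Call $(x,z)$ \emph{bad} if $W'$, given these ends, has a jump with probability more than $1/2$. At most $4\cdot10^{-5}N^2$ pairs are bad. Let $U_1$ consist of the vertices that are the first entry of at most $N/4$ bad pairs, and define $U_2$ in the same way for second entries. Each of these sets misses at most $N/1000$ vertices.

Draw $x\in U_1$ and $z\in U_2$ independently and uniformly. Draw $y$ uniformly from the at least $N/2$ vertices for which neither $(x,y)$ nor $(y,z)$ is bad. Follow $W'$ from $x$ to $y$ and then from $y$ to $z$, both times conditioned on having no jump. Each half gives every outcome at most $5$ times its probability under $W'$. The length is at most $22(\log s)^{1/1000}\le\eta_*^{-1/100}$. So this is an $\eta_*$-route, and its marginals $\nu_t$ are $5$-flat.

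We list the following distributions, each with $\theta=\eta_*/9$:
\begin{itemize}
\item $(10\mu-\nu_t)/9$ for every $t$;
\item for $j=1,2$, the uniform distribution on a set of size $\lceil N/100\rceil$ containing $U\setminus U_j$.
\end{itemize}
If (R4) fails, an increment of the first kind is correct. If $\mu(f\mathbf 1_{U\setminus U_j})\ge1/10$ for some $j$, one of the second kind is correct. Otherwise both expectations in (R5) are at least $1/2-1/10-o(1)\ge1/3$, and the route is correct.
\end{proof}

\subsection{Shortening a Route}

The next lemma is the heart of the proof. It trades accuracy for length.

\begin{lemma}\label{lem:shorten}
Let $\eta_*\le\eta\le\eta_0^2$ and $\eta'=\sqrt\eta$. There is a randomized polynomial-time procedure that, given an $\eta$-route, returns either a blockade of $U$, or a walk and at most $\log s$ small increments. If the given route is correct, then at least one of the following holds.
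\begin{enumerate}
\item[(i)] With probability at least $\eta^2/k$, it returns a blockade or a correct small increment.
\item[(ii)] With probability at least $\eta$, the returned walk is a correct $\eta'$-route.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=(X_0,\dots,X_m)$ be the route, with marginals $\nu_t$. Put $K=s^\eta$, so that $K\ge\exp(\sqrt{\log s})$ and $K^3\le s$. If any use of Lemma~\ref{lem:mix} below gives a blockade, we return it.

\emph{Inserting mixing walks.} Find $K$-mixing walks $W$ on $\nu_0$ and $W'$ on $\nu_m$. For $y$ and $y'$ in the supports of $\nu_0$ and $\nu_m$, define a walk $R^{yy'}$ as follows. Draw $X_0$ as the last vertex of $W$ given that the first is $y$. Independently, draw $X_m$ as the first vertex of $W'$ given that the last is $y'$. Then follow $R$ conditioned on these ends.

The ends of $R$ are independent. Hence $R^{yy'}$ gives every outcome at most $K^2$ times its probability under $R$, and its average over independent $y\sim\nu_0$ and $y'\sim\nu_m$ is $R$. In particular, its marginals $\nu_t^{yy'}$ are $K^3$-flat. For all $y,y',t$, find a $K^3$-mixing walk $W_t^{yy'}$ on $\nu_t^{yy'}$.

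Now draw $y\sim\nu_0$ and $y'\sim\nu_m$ independently, and form the long walk
\[
x\xrightarrow{W}p_{-1}\xrightarrow{W}y\xrightarrow{W}u_0\Rightarrow p_0\Rightarrow v_0\to u_1\Rightarrow\cdots\to u_m\Rightarrow p_m\Rightarrow v_m\xrightarrow{W'}y'\xrightarrow{W'}p_{m+1}\xrightarrow{W'}z .
\]
Given $y$ and $y'$, the part from $u_0$ to $v_m$ is a Markov chain on the named vertices, started from $u_0\sim\nu_0^{yy'}$. The two arrows $\Rightarrow$ next to $p_t$ are copies of $W_t^{yy'}$, and $v_t\to u_{t+1}$ is distributed as step $t$ of $R^{yy'}$, with its mark. The pieces from $y$ to $u_0$ and from $v_m$ to $y'$ are copies of $W$ and $W'$ conditioned on their ends. The outer pieces are obtained by running $W$ backward twice from $y$ and $W'$ forward twice from $y'$.

For $-1\le i\le m$, let $\Sigma_i$ be the segment from $p_i$ to $p_{i+1}$, with $y$ and $y'$ averaged out. By Lemma~\ref{lem:mix}, it has the following properties.
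\begin{itemize}
\item Its length is at most $15\eta^{-1/1000}+1\le\eta^{-1/200}$.
\item Each of its marginals is one of the $\nu_t$, and its arc measures are $SK^6$-flat.
\item Its defect is at most $9K^{-1/10}+\eta/\log s\le2\eta/\log s$.
\end{itemize}

\emph{Conditioning.} Let $G$ consist of $x,y,y',z$ and all $u_t,v_t$. Given $G$, the vertices $p_{-1},\dots,p_{m+1}$ are independent. Let $\kappa_i$ be the law of $p_i$ given $G$. Then $\kappa_{-1}$ depends only on $(x,y)$ and $\kappa_{m+1}$ depends only on $(y',z)$, so these two random distributions are independent.

Each $\kappa_i$ is $K^{10}$-flat with probability at least $1-1/K$. To see this, fix $y$ and $y'$, let $0\le i\le m$, and write $\nu=\nu_i^{yy'}$. If $\omega$ is the joint law of $(u_i,v_i)$, then
\[
\kappa_i(p)\le K^6\,\nu(p)\,\frac{\nu(u_i)\nu(v_i)}{\omega(u_i,v_i)} .
\]
The fraction exceeds $K$ with probability at most $1/K$, and $\nu$ is $K^3$-flat. The same calculation, without fixing $y$ and $y'$, applies to $\kappa_{-1}$ and $\kappa_{m+1}$.

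\emph{Resampling.} Call a pair $(p,p')$ \emph{rare} for $i$ if it is the pair of ends of $\Sigma_i$ with probability less than $1/(KN^2)$. Define a walk $R_i^G$ by drawing $p\sim\kappa_i$ and $p'\sim\kappa_{i+1}$ independently. If $(p,p')$ is not rare, follow $\Sigma_i$ conditioned on these ends, and \emph{not} on $G$. If it is rare, use the sequence $(p,\dots,p,p')$ of the same length, with all steps marked as jumps.

The walk $R_i^G$ satisfies (R1) for $\eta'$. Averaged over $G$, it agrees with $\Sigma_i$ outside an event of probability at most $1/K$. If $\kappa_i$ and $\kappa_{i+1}$ are $K^{10}$-flat, then it gives every outcome with non-rare ends at most $K^{21}$ times its probability under $\Sigma_i$. In that case its marginals are $K^{23}$-flat and its arc measures are $SK^{27}$-flat. Put $\theta=\eta^{0.9}$, and note that $K^{27}\le s^\theta\le s^{\eta'}$.

The procedure draws $G$ and a uniformly random index $i$. It returns $R_i^G$, together with the small increments $(\nu,\theta)$ for all $s^\theta$-flat marginals $\nu$ of $R_i^G$.

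\emph{Analysis.} Assume that $R$ is correct and that (i) fails. Let $F_{i,\tau}$ be the mean of $f$ under the $\tau$-th marginal of $R_i^G$. This is a function of $G$ with values in $[0,2k]$. By (R4),
\[
\E F_{i,\tau}\ge1-\eta-2k/K\ge1-2\eta .
\]
Each index is chosen with probability $1/(m+2)\ge\eta$. Since (i) fails, we get
\[
\PP[F_{i,\tau}\ge1+\theta]\le\eta/k+2/K\le2\eta/k.
\]
Consequently,
\begin{equation}\label{eq:mart}
\E(F_{i,\tau}-1-\theta)_+\le4\eta\qquad\text{and}\qquad\E(1+\theta-F_{i,\tau})_+\le\theta+6\eta\le2\theta .
\end{equation}
By Markov's inequality, $\PP[F_{i,\tau}<1-\eta']\le2\eta^{0.4}$. Similarly, the defect of $R_i^G$ has mean at most $3\eta/\log s$, so it exceeds $\eta'/\log s$ with probability at most $3\eta'$. Take a union bound over $i$ and $\tau$. With probability at least $1-\eta^{0.3}$, every $R_i^G$ is an $\eta'$-route that satisfies (R4). In particular, $\kappa_i(f)\ge1-\eta'$ for all $i$.

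It remains to obtain (R5), whose threshold for $\eta'$ is $q=1/3-\eta^{1/200}$. By (R5) for $R$,
\[
\E\,\kappa_{-1}(f^+)=\nu_0(f^+)\ge q+2\eta^{1/100}.
\]
Since $\kappa_{-1}(f^+)\le F_{-1,0}$, the first bound in~\eqref{eq:mart} gives
\[
\E\,\kappa_{-1}(f^+)\le q+2\,\PP[\kappa_{-1}(f^+)\ge q]+4\eta.
\]
So $\kappa_{-1}(f^+)\ge q$ with probability at least $\eta^{1/100}/2$. The same holds for the independent event $\kappa_{m+1}(f^-)\ge q$. With probability at least $\eta^{1/50}/4-\eta^{0.3}\ge\eta^{1/50}/8$, both events occur along with the event of the previous paragraph.

In that case, let $i\le m$ be largest with $\kappa_i(f^+)\ge q$. If $i=m$, then $\kappa_{i+1}(f^-)\ge q$. If $i<m$, then $\kappa_{i+1}(f^-)>1-\eta'-q\ge q$. Either way, $R_i^G$ is a correct $\eta'$-route. The procedure chooses this index with probability $1/(m+2)$, and $\eta^{1/50}/(8(m+2))\ge\eta$. This proves (ii).
\end{proof}

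\subsection{Completing the Proof of Lemma~\ref{lem:search}}

One \emph{trial} applies Lemma~\ref{lem:start}, and then Lemma~\ref{lem:shorten} with $\eta=\eta_*,\eta_*^{1/2},\dots,\eta_0^2$. It stops early if it finds a blockade or if a returned walk violates one of the conditions (R1)--(R3), which we can check. It keeps all small increments and the final route, fewer than $\log^2n$ items in total.

The product of the values of $\eta$ is at least $\eta_*^2$. So a trial finds a blockade or a correct item with probability at least $\eta_*^2\cdot\eta_*^2/k\ge1/(k\log^2s)$. The procedure \textsc{Search} runs $\lceil k\log^4n\rceil$ independent trials. It returns a blockade if it finds one, and all the kept items otherwise. \qed

\section{From Routes to Increments}\label{sec:increment}

In this section we prove Lemma~\ref{lem:route}. We first treat a single distribution on pairs, and then apply the result three times along the route.

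\subsection{Unbalancing}

Let $T=Ss^{50}$. For a distribution $\pi$ on $U^2$, let $\pi^1$ and $\pi^2$ be its marginals, and let $\pi_u$ be the law of the second coordinate given that the first is $u$. We call $\pi$ \emph{$\delta$-irregular} if
\[
\pi^1(f)\ge1-\delta,\qquad\pi^2(f)\ge1-\delta,\qquad\E_{u\sim\pi^1}\bigl[f(u)\,|\pi_u(f)-1|\bigr]>100\sqrt\delta .
\]

\begin{lemma}\label{lem:hole}
Let $\eta_0\le\delta\le10^{-6}$. There is a randomized polynomial-time procedure that, given $\delta$ and a $T$-flat $\delta$-irregular distribution $\pi$, finds a large increment, with a factor $s$ to spare in the probability of success. The number $\lambda$ that it returns takes one of $O_k(1)$ values.
\end{lemma}

\begin{proof}
We describe $O_k(1)$ ways to produce a pair $(\nu,\lambda)$, and the procedure chooses one of them at random. Factors that depend only on $k$ are less than $s$ and are absorbed by taking $C_2$ large.

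Let $\lambda_*=1+\delta$. The first two options are to return $\lambda_*$ with $\pi^1$, or with $\pi_u$ for $u\sim\pi^1$. The distribution $\pi^1$ is $T$-flat. The distribution $\pi_u$ is $Ts$-flat unless $\pi^1(u)<1/(sN)$, which has probability at most $1/s$. So we may assume that $\pi^1(f)\le1+\delta$, and that $\pi_u(f)\le1+\delta$ except with probability $2/s$. Then $\E[f(u)(\pi_u(f)-1)_+]\le2\delta$, and irregularity gives
\[
\E_{(u,v)\sim\pi}[f(u)f(v)]\le1+5\delta-100\sqrt\delta\le1-\eps,\qquad\text{where }\eps=32\sqrt\delta .
\]

Let $\mathcal P$ be the convex set of pairs $(g,F)$, with $g\in[0,2k]^U$ and $F\in[0,4k^2]^{U\times U}$ symmetric, such that
\[
F\succeq gg^{\mathsf T},\qquad\pi^1(g)\ge1-\delta,\qquad\pi^2(g)\ge1-\delta,\qquad\pi(F)\le1-\eps .
\]
It contains $(f,ff^{\mathsf T})$. Let $p$ be the least odd integer that is at least $3\log(2T)$, so that $1.4^p>2T$. Put $c_*=T/\delta$. For the integers $i\ge0$ with $2^{i-1}\eps\le4k^2$, put
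\[
h_i=2^{i-1}\eps,\qquad\lambda_i=1+h_i/4,\qquad c_i=2^{(i+1)p+3}/\eps .
\]
With $u$ and $v$ independent and uniform in $U$, define
\[
\Psi(g,F)=c_*\,\E\bigl(g(v)-\lambda_*\bigr)_++\sum_ic_i\,\E\bigl(F(u,v)-\lambda_ig(u)\bigr)_+ .
\]

\emph{We claim that $\Psi>1$ on $\mathcal P$.} Suppose that $\Psi(g,F)\le1$. For $j=1,2$, the marginal $\pi^j$ is $T$-flat, so $\pi^j((g-\lambda_*)_+)\le\delta$. Together with $\pi^j(g)\ge1-\delta$, this gives $\pi^j(|g-\lambda_*|)\le4\delta$. Let $Z=\{v:|g(v)-1|\le\eps/10\}$. Outside $Z$ we have $|g-\lambda_*|\ge\eps/11$, so $\pi(Z\times Z)\ge1-88\delta/\eps\ge1-\eps/10$.

Let $\Gamma$ equal $F-gg^{\mathsf T}$ on $Z\times Z$ and $0$ elsewhere. It is positive semidefinite, and
\[
\pi(\Gamma)\le1-\eps-(1-\eps/10)^3\le-0.7\eps .
\]
Write $\Gamma_+$ and $\Gamma_-$ for its entrywise positive and negative parts. Jensen's inequality and flatness give $\E\,\Gamma_-(u,v)^p\ge(0.7\eps)^p/T>2h_0^p$. By the Schur product theorem, $\E\,\Gamma(u,v)^p\ge0$. Since $p$ is odd, it follows that
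\begin{equation}\label{eq:unbalance}
\E\,\Gamma_+(u,v)^p>2h_0^p .
\end{equation}
On the other hand, if $\Gamma(u,v)\ge h_i$, then $u,v\in Z$ and
\[
F(u,v)-\lambda_ig(u)=\Gamma(u,v)+g(u)\bigl(g(v)-\lambda_i\bigr)\ge h_i-1.01\,(\eps/10+h_i/4)\ge h_i/2 .
\]
As $\Psi\le1$, this event has probability at most $2/(c_ih_i)$. Therefore
\[
\E\,\Gamma_+(u,v)^p\le h_0^p+\sum_i(2h_i)^p\frac2{c_ih_i}=h_0^p+\sum_i2^{-i-1}h_0^p\le2h_0^p,
\]
which contradicts~\eqref{eq:unbalance}. This proves the claim.

We have $a_+=\max_{0\le w\le1}wa$. By the minimax theorem, there are functions $w_*$ and $w_i$ with values in $[0,1]$ such that, for all $(g,F)\in\mathcal P$,
\[
c_*\,\E\bigl[w_*(v)(g(v)-\lambda_*)\bigr]+\sum_ic_i\,\E\bigl[w_i(u,v)(F(u,v)-\lambda_ig(u))\bigr]\ge1 .
\]
Semidefinite programming finds such functions in polynomial time, with $1/2$ on the right. (The proof of the claim tolerates an inverse-polynomial relaxation of the constraints of $\mathcal P$, so approximate optimization suffices.)

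Substitute $(f,ff^{\mathsf T})$. One of the $O_k(1)$ terms is then $\Omega_k(1)$.
\begin{itemize}
\item If it is the first term, the distribution $\nu$ proportional to $w_*$ has $\nu(f)\ge\lambda_*$. It is $O_k(c_*)$-flat, because $\E w_*=\Omega_k(1/c_*)$.
\item If it is term $i$, then $\E_u\bigl[f(u)\,\E_v[w_i(u,v)(f(v)-\lambda_i)]\bigr]=\Omega_k(1/c_i)$. Both factors are at most $2k$. So for an $\Omega_k(1/c_i)$ fraction of the vertices $u$, the inner expectation is $\Omega_k(1/c_i)$. For such $u$, the distribution $\nu$ proportional to $w_i(u,\cdot)$ is $O_k(c_i)$-flat and has $\nu(f)\ge\lambda_i$.
\end{itemize}
The remaining options are to return these distributions, with a uniformly random $u$ in the second case. We have $c_*=s^{O(1)}$, $c_i=s^{O(i+1)}$ and $\log\lambda_i=\Omega(i+1)$, with absolute implied constants. Also $\lambda_*$ and all $\lambda_i$ are at least $1+\eta_0$. The lemma follows for a sufficiently large $C_2$.
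\end{proof}

\subsection{Completing the Proof of Lemma~\ref{lem:route}}

Write $\eta=\eta_0$, and let $(X_0,\dots,X_m)$ be a correct $\eta$-route, so $m\le\eta^{-0.01}$. Apply Lemma~\ref{lem:mix}(a) to the laws of $X_0$ and $X_m$. Use the two resulting steps to extend the route to a walk
\[
(Y,X_0,\dots,X_m,Y'),
\]
drawing $Y$ given $X_0$ and, independently, $Y'$ given $X_m$. Then $Y$ and $Y'$ are independent and have the laws of $X_0$ and $X_m$. The extended walk has defect $o(1)$. Conditioning on $Y$ and $Y'$ multiplies the probability of any outcome of the route by at most $s^{40}$.

The procedure draws $y$ and $y'$ as independent copies of $Y$ and $Y'$. It then applies Lemma~\ref{lem:hole} to a random one of the following $O(m)$ distributions:
\begin{enumerate}
\item the law of $(Y,X_t)$, with $\delta_1=\eta$;
\item the law of $(Y',X_t)$ given $Y=y$, with $\delta_2=\eta^{0.4}$;
\item the law of $(X_t,X_{t+1})$, or of $(X_{t+1},X_t)$, given $Y=y$, $Y'=y'$ and that step $t$ is not a jump, with $\delta_3=2\eta^{0.15}$.
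\end{enumerate}
Those of the first two types are $T$-flat. So are those of the third type, provided the conditional probability of a jump is at most $1/2$. It suffices to show that, with probability $\Omega_k(1)$ over $y$ and $y'$, one of these distributions is $T$-flat and irregular for its parameter.

Suppose that none of the first type is irregular. By (R4), for every $t$,
\[
\E\Bigl[f(Y)\,\bigl|\E[f(X_t)\mid Y]-1\bigr|\Bigr]\le100\sqrt\eta .
\]
Call $y$ \emph{good} if $y\in I^+$ and $|\E[f(X_t)\mid Y=y]-1|\le\delta_2$ for all $t$. By (R5) and Markov's inequality,
\[
\E\bigl[f(Y)\mathbf 1_{Y\text{ good}}\bigr]\ge\tfrac14-200m\,\eta^{0.1}\ge\tfrac15 .
\]
Hence $y$ is good with probability at least $1/(10k)$.

Fix a good $y$ for which no distribution of the second type is irregular. The same argument, with error $200m\,\eta^{0.05}$, shows that with probability at least $1/(10k)$ we have $y'\in I^-$ and
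\begin{equation}\label{eq:dense}
\E[f(X_t)\mid Y=y,\,Y'=y']\ge1-\eta^{0.15}\qquad\text{for all }t .
\end{equation}
Outside a set of pairs $(y,y')$ of probability $o(1)$, the defect given $Y=y$ and $Y'=y'$ is $o(1)$. Condition on a pair with all these properties. We show that a distribution of the third type is irregular.

No arc goes from $I^+$ to $I^-$, so $\E f^-(X_0)=o(1)$ and $\E f^+(X_m)=o(1)$. By~\eqref{eq:dense}, the quantity $\E f^+(X_t)$ drops by at least $0.9$ between $t=0$ and $t=m$. So there is a step whose law $\pi$, given that it is not a jump, satisfies
\[
\pi^1(f^+)-\pi^2(f^+)\ge\frac1{2m},\qquad\pi^1(f)\ge1-\delta_3,\qquad\pi^2(f)\ge1-\delta_3 .
\]
Every arc $uv$ has $f^+(u)f(v)=f^+(u)f^+(v)\le f(u)f^+(v)$. If neither $\pi$ nor its transpose were $\delta_3$-irregular, we would get
\[
\pi^1(f^+)-100\sqrt{\delta_3}\ \le\ \E_\pi[f^+(u)f(v)]\ \le\ \E_\pi[f(u)f^+(v)]\ \le\ \pi^2(f^+)+100\sqrt{\delta_3}.
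\]
This would give $\eta^{0.01}/2\le300\,\eta^{0.075}$, which is false for small $\eta$.

The procedure thus applies Lemma~\ref{lem:hole} to a suitable distribution with probability $\Omega_k(1)$. The spare factor $s$ in that lemma covers this loss and the choice among $O_k(1)$ values of $\lambda$. \qed

\section{The Dependence on $\ell$}\label{sec:limit}

The following application of randomized graph products, in the manner of Berman and Schnitger~\cite{BS92}, shows what it would take to improve the order of the exponent in Corollary~\ref{cor:color}.

\begin{proposition}
Suppose that $g(\ell)\to\infty$ and that, for every $\ell$, a randomized polynomial-time algorithm colors $\ell$-dicolorable digraphs with $O(n^{1-g(\ell)/\log\ell})$ colors. Then for every $\eps>0$, a randomized polynomial-time algorithm colors $3$-colorable graphs with $O(n^\eps)$ colors.
\end{proposition}

\begin{proof}
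Let $H$ be a $3$-colorable graph on $n$ vertices, and let $t$ be a large constant. Draw $N=\lceil n^{\eps t}\rceil$ independent uniform $t$-tuples of vertices. Join two of them by a digon if they are adjacent in some coordinate. This digraph is $3^t$-dicolorable. The assumed algorithm finds a color class of size $\Omega(n^{\eps g(3^t)/\log3})$, which is at least $n^2$ when $t$ is large. The projections of this class are independent sets of $H$.

A product of $t$ sets of size at most $n^{1-\eps}$ contains at most $2$ of the tuples in expectation. It therefore contains $n^2$ of them with probability at most $2^{n^2}/(n^2)!$. There are at most $2^{nt}$ such products. So with high probability some projection has more than $n^{1-\eps}$ vertices. Removing such sets repeatedly gives the coloring.
\end{proof}

\section{Conclusions and Open Questions}

We have shown that an acyclic set of linear size suffices for finding one of polynomial size, with an exponent that decays only logarithmically in the density. Our constants are far too small to affect the case of two colors, so the following question of~\cite{CGKNT26} remains open.

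\begin{question}
Is there an $\eps>0$ such that $2$-dicolorable digraphs can be colored with $O(n^{1/2-\eps})$ colors in polynomial time?
\end{question}

One obstacle is that our procedure for large increments loses a large power of $s$, and each phase discards the blockades found before it. It would already be interesting to match the known exponent for two colors under the weaker promise.

\begin{question}
If $\alphav(D)\ge n/2$, can an acyclic set of size $n^{1/2-o(1)}$ be found in polynomial time?
\end{question}

\end{document}
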